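\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\LL{\mathcal{L}}
\def\II{\mathcal{I}}
\def\PP{\mathcal{P}}
\def\QQ{\mathcal{Q}}
\def\RR{\mathcal{R}}
\def\MM{\mathcal{M}}
\def\TT{\mathcal{T}}
\def\MA{\mathrm{M}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\uD{\underline{\Delta}}
\def\oD{\overline{\Delta}}
\def\lmin{\lambda_{\min}}
\def\pscal#1#2{\langle#1,#2\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\detp}{det_+}

\begin{document}
\title[Monge--Kantorovich system between convex bodies]{Regularity for the Monge--Kantorovich system between disjoint convex bodies in every dimension}
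\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Monge's mass transfer problem between two disjoint convex bodies of $\R^n$. The densities are uniform or, more generally, positive, Lipschitz and log-concave, and the cost is the Euclidean distance or a smooth Minkowski distance. We prove that the transport rays entering both bodies fill an open set, on which the potential is $C^{2,\alpha}$ and the transport density and the monotone optimal map are $C^{0,\alpha}$, for every $\alpha<1$. If the bodies are strictly convex, the transport density is continuous in the whole space, and the map is continuous in the interior of the source away from the endpoints of the rays. Such continuity results were known only in the plane. The proof rests on a hidden convexity in the nonlocal elliptic equation that expresses the balance of mass along the rays.
\end{abstract}

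\maketitle

\section{Introduction}

Let $X,Y\subset\R^n$, $n\ge2$, be disjoint convex bodies, carrying densities $f_X$, $f_Y$ with the same total mass, and let $\rho$ be a gauge function with polar $\rho^0$. The subject of this paper is the system
\begin{equation}\label{f:syst}
\begin{cases}
-\dive(v\,D\rho(Du))=f:=f_Y-f_X&\text{in }\R^n,\\
\rho(Du)\le1,\quad v\ge0&\text{in }\R^n,\\
\rho(Du)=1&\text{in }\{v>0\}.
\end{cases}
\end{equation}
It describes the cheapest way of moving $f_X$ onto $f_Y$ when a unit mass travels from $p$ to $p'$ at cost $\rho^0(p'-p)$. The mass moves along segments, the \emph{transport rays}. The function $u$ is the Kantorovich potential, and $v$ is the \emph{transport density}, which is also the optimal conductivity in the shape optimization problem of \cite{BB}. For the Euclidean norm, $n=3$ and constant densities, this is Monge's problem of the \emph{d\'eblais et remblais}.

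The existence of optimal maps, and the uniqueness of $v$ and of the optimal map which is monotone on each ray, are classical (see \cite{EG,CFM,TW,FM,Am}). Much less is known about regularity. In the sandpile version of \eqref{f:syst}, where $f\ge0$ and $u=0$ on the boundary of a $C^2$ domain, $v$ is continuous in every dimension (see \cite{CCCG}, and Crasta and Malusa \cite{CM} for general gauges). There the rays are the normals to a \emph{given} $C^2$ hypersurface, and $v$ is computed from its curvatures and its cut locus. In Monge's problem the hypersurface normal to the rays is unknown, and the geometry of the rays only gives bounds on its curvatures.

For $n=2$ the balance of mass on a ray determines the only curvature. In this dimension Fragal\`a, Gelli and Pratelli \cite{FGP} proved the continuity of $v$, and of the monotone map away from the endpoints of the rays, for continuous positive densities with disjoint convex supports. Li, Santambrogio and Wang treated a class of overlapping planar data in \cite{LSW2}. In \cite{LSW1} they bounded, in any dimension, the eigenvalues of the Jacobian matrices of approximate optimal maps, but such bounds give no modulus of continuity. For overlapping data, counterexamples to Lipschitz, H\"older and Sobolev estimates can be found in \cite{LSW1,CI,Dw}. To our knowledge, no analogue of the theorem of \cite{FGP} was available for $n\ge3$, even for constant densities.

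We prove such an analogue in every dimension. We assume that the densities are positive and Lipschitz, and that $f_X^{-1/(n+1)}$ and $f_Y^{-1/(n+1)}$ are convex. The last condition holds for constant and for log-concave densities. Call a ray \emph{proper} if it meets the interiors of both bodies, and let $G$ be the union of the proper rays, without their endpoints. Theorem~\ref{t:main} states that:
\begin{itemize}
\item[(a)] $G$ is open, $u\in C^{2,\alpha}_{loc}(G)$ and $v\in C^{0,\alpha}_{loc}(G)$ for every $\alpha<1$;
\item[(b)] the monotone optimal map is a homeomorphism of $G\cap\inte X$ onto $G\cap\inte Y$, locally $C^{0,\alpha}$ together with its inverse;
\item[(c)] if $X$ and $Y$ are strictly convex, then $v\in C(\R^n)$, and the only interior points of $X\cup Y$ outside $G$ are endpoints of rays.
\end{itemize}
Thus \emph{every} proper ray is regular. The endpoints form a cut locus, which cannot be removed from the statement (see Remark~\ref{r:cut}). The result is a counterpart, for Monge's cost, of Caffarelli's interior regularity theorem for the quadratic cost \cite{Ca}. We do not know whether the convexity assumption on the densities can be dropped for $n\ge3$.

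On a hyperplane separating $X$ from $Y$, the balance of mass is an equation $\Phi_-=\Phi_+$, where $\Phi_\mp$ are the masses that a ray collects in $X$ and delivers in $Y$. This equation is fully nonlinear, it degenerates on short rays, and it is nonlocal because a ray stops when it meets another one. Our starting point is that $1/\Phi_-$ and $1/\Phi_+$ are \emph{convex} operators, nonlocal terms included (Lemma~\ref{l:conv}). In Section~\ref{s:rays} we blow up the equation around a ray. In Section~\ref{s:pog} we show that the limit has no short rays, and in Section~\ref{s:liou} that it is asymptotic to quadratic polynomials. Section~\ref{s:reg} converts this information into $C^{2,\alpha}$ regularity, and Section~\ref{s:main} contains the main theorem.

\section{Notation and Preliminaries}

\subsection{Basic notation}
We set $m=n-1$. Balls in $\R^m$ are denoted by $B_r(x)$, and $B_r=B_r(0)$. For a symmetric matrix $A$, $\lmin(A)$ is the least eigenvalue, and $A[\xi]=\pscal{A\xi}{\xi}$. We put $\detp A=\det A$ if $A\ge0$ and $\detp A=0$ otherwise. This function is nondecreasing and locally Lipschitz. The letter $C$ denotes positive constants, which may change from line to line.

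If $\psi$ is differentiable at $y$ and $z\neq0$, we set
\[
\Delta_z\psi(y)=2\,\frac{\psi(y+z)-\psi(y)-\pscal{D\psi(y)}{z}}{|z|^2},\qquad
\uD\psi=\inf_z\Delta_z\psi,\qquad \oD\psi=\sup_z\Delta_z\psi .
\]
We say that $\psi$ is twice differentiable at $y$ if it has a second order Taylor expansion there. In that case $\uD\psi\,I\le D^2\psi\le\oD\psi\,I$ at $y$.

\subsection{Convex envelopes}
Let $q$ be continuous, and either defined on a closed ball or superlinear on $\R^m$. We denote by $q^{**}$ its convex envelope, by $\mathcal C(q)=\{q=q^{**}\}$ the contact set, and by $\MA[q]$ the Monge--Amp\`ere measure of $q^{**}$ in the interior of the domain. Thus $\MA[q](E)$ is the Lebesgue measure of the set of $\xi$ such that $q-\pscal{\xi}{\cdot}$ attains its minimum at a point of $E$. We use the following standard facts (see \cite{CC,Fi,Mc}).
\begin{itemize}
\item[(M1)] Monge--Amp\`ere measures converge weakly under locally uniform convergence of convex functions.
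\item[(M2)] $\MA[q]$ is concentrated on $\mathcal C(q)$. If $q$ is a difference of convex functions, the absolutely continuous part of $\MA[q]$ has density $\one_{\mathcal C(q)}\det D^2q$. If $q$ is semiconcave, there is no singular part.
\item[(M3)] $\MA[q]\le\MA[q+\chi]$ for every convex $\chi$.
\end{itemize}
Property (M2) contains \emph{Jensen's lemma}: if a semiconcave function has its minima in the interior of the domain, then after an arbitrarily small linear perturbation it has a minimum point outside any prescribed null set.

\subsection{A convexity lemma}
The Borell--Brascamp--Lieb inequality \cite{Bo,BL} has the following special case. If $H\colon\R\times\R^N\to[0,\infty)$ and $H^{-1/2}$ is convex (the value $+\infty$ being allowed), then $\xi\mapsto(\int H(s,\xi)\,ds)^{-1}$ is convex. The next lemma is a relative of Ball's functional form of Busemann's theorem \cite{Ba}.

\begin{lem}\label{l:conv}
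Let $0<c<d$, and let $g$ be positive and continuous on $[c,d]$, with $g^{-1/(m+2)}$ convex. For $A$ symmetric and $\mu\in\R$ let
\begin{equation}\label{f:Phi}
\Phi(A,\mu)=\int_c^d g(t)\,\detp(I+tA)\,\one_{\{1+t\mu>0\}}\,dt .
\end{equation}
Then $\Phi$ is locally Lipschitz and nondecreasing, and $1/\Phi$ is convex.
\end{lem}

\begin{proof}
Only convexity needs a proof. In the variable $s=1/t$ the integrand is positive on the convex set $\{1/d\le s\le1/c,\ sI+A>0,\ s+\mu>0\}$. There it equals $\alpha^{-m-2}\beta^m$, where $\alpha=s\,g(1/s)^{-1/(m+2)}$ is convex and $\beta=\det(sI+A)^{1/m}$ is concave. Its power $-1/2$ is $\beta(\alpha/\beta)^{(m+2)/2}$. This is a convex function of $(\alpha,\beta)$, increasing in $\alpha$ and decreasing in $\beta$, hence a convex function of $(s,A,\mu)$.
\end{proof}

\section{Transport rays}\label{s:rays}

The following assumptions are in force from now on.
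\begin{itemize}
\item[(H1)] $\rho$ is the gauge of a convex body with the origin in its interior, whose boundary is $C^2$ with positive principal curvatures, and $\rho^0\in C^3(\R^n\setminus\{0\})$.
\item[(H2)] $X,Y$ are disjoint compact convex sets with nonempty interior. The functions $f_X,f_Y$ are positive and Lipschitz on $X,Y$ respectively, vanish elsewhere, and have the same integral.
\item[(H3)] $f_X^{-1/(n+1)}$ is convex on $X$ and $f_Y^{-1/(n+1)}$ is convex on $Y$.
\end{itemize}

We fix a Kantorovich potential, that is, a maximizer of $\int uf$ among the functions with $u(p')-u(p)\le\rho^0(p'-p)$ for all $p,p'\in\R^n$. By duality, equality holds on the support of every optimal plan $\gamma$. The transport density of $\gamma$ is the measure
\begin{equation}\label{f:v}
\int\zeta\,dv=\int\!\!\int_0^1\zeta(p+s(p'-p))\,\rho^0(p'-p)\,ds\,d\gamma(p,p').
\end{equation}
A \emph{ray} is a maximal segment $[p,p']$ with $p\in X$, $p'\in Y$ and $u(p')-u(p)=\rho^0(p'-p)$. Every point of $X\cup Y$ lies on a ray.

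We choose coordinates $(x,t)\in\R^m\times\R$ with $X\subset\{-t_1<t<-t_0\}$ and $Y\subset\{t_0<t<t_1\}$, where $t_0>0$. The \emph{foot} of a ray is the point $y$ such that $(y,0)$ lies on it. We have
\[
\max_{p'\in Y}\big[u(p')-\rho^0(p'-(y,0))\big]\le u(y,0)\le\min_{p\in X}\big[u(p)+\rho^0((y,0)-p)\big],
\]
with equalities at the feet. The left-hand side is semiconvex and the right-hand side is semiconcave. By Ilmanen's lemma (see \cite{Be}) there is a function $w\in C^{1,1}_{loc}(\R^m)$ lying between them.

The function $\LL(\xi)=\rho^0(\xi,1)$ has bounded first and second derivatives, and $D^2\LL>0$. On the open set $\mathcal U=\{Dw\in D\LL(\R^m)\}$ we define
\[
V=(D\LL)^{-1}(Dw),\qquad S=D^2\LL(V),\qquad \Psi(y,t)=(y+tV(y),t).
\]
These maps are locally Lipschitz, and the Jacobian of $\Psi$ is
\[
J(y,t)=\det\big(S(y)+tD^2w(y)\big)/\det S(y).
\]
For $y\in\mathcal U$, $z\in\R^m$ and $t\ne0$ let
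\[
\Xi(y,z,t)=w(z)-w(y)+t\Big[\LL\Big(V(y)+\frac{y-z}t\Big)-\LL(V(y))\Big].
\]
With $\xi=(y-z)/t$ we have
\[
\partial_t\Xi=-\int_0^1sD^2\LL(V+s\xi)[\xi]\,ds,\qquad D_y\Xi=(I+tDV)^T\big(D\LL(V+\xi)-D\LL(V)\big).
\]
Hence, locally uniformly in $y$, for $t_0\le|t|\le t_1$ and $\ell=\min\{|z-y|,1\}$,
\begin{gather}
\partial_t\Xi\le-\ell^2/C,\qquad|D_y\Xi|\le C\ell,\label{f:Xi1}\\
2t\,\Xi=S(y)[z-y]+t|z-y|^2\Delta_{z-y}w(y)+O(|z-y|^3).\label{f:Xi2}
\end{gather}
We say that $z$ \emph{cuts $y$ at time $t$} if $t\,\Xi(y,z,t)<0$. The times $t\in[-t_1,t_1]$ at which no point cuts $y$, together with $0$, form a closed interval $\II(y)=[\tau_-(y),\tau_+(y)]$. From \eqref{f:Xi1} we immediately get the following estimate.

\begin{lem}\label{l:cut}
Let $y,y'$ lie in a fixed closed ball contained in $\mathcal U$, and let $t,t'$ have the same sign, with $t_0\le|t|<|t'|\le t_1$. If $z$ cuts $y$ at time $t$ and does not cut $y'$ at time $t'$, and if $\ell=\min\{|z-y|,1\}\ge2|y-y'|$, then $|t'-t|\le C|y-y'|/\ell$.
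\end{lem}

\begin{prop}\label{p:eq}
Almost every $p=(x,t)\in X\cup Y$ equals $\Psi(y,t)$ for exactly one $y=\pi(p)\in\mathcal U$ with $t\in\II(y)$. For every bounded Borel function $\zeta$ on $\R^n$,
\begin{equation}\label{f:area}
\int\zeta f\,dp=\int_{\mathcal U}\int_{\II(y)}(\zeta f)(\Psi(y,t))\,J(y,t)\,dt\,dy .
\end{equation}
Moreover $\pi_\#f_X=\pi_\#f_Y$, that is,
\begin{equation}\label{f:eq}
\int_{\II(y)}f(\Psi(y,t))\,\detp\big(S(y)+tD^2w(y)\big)\,dt=0\qquad\text{for a.e. }y\in\mathcal U .
\end{equation}
\end{prop}

\begin{proof}
If $p\in Y$, the function $z\mapsto w(z)+t\LL((x-z)/t)$ has minimum $u(p)$, attained at the foot of any ray through $p$. If $p\in X$, the same holds with the maximum. An extremum point $y$ satisfies $Dw(y)=D\LL((x-y)/t)$. Therefore the extremum points are exactly the $y$ with $\Psi(y,t)=p$ and $t\in\II(y)$. If $p$ is an interior point at which $u$ is differentiable, then $D_xu(p)=D\LL((x-y)/t)$, so $y$ is unique. By \eqref{f:Xi2}, $S+tD^2w\ge0$ for $t\in\II(y)$, and \eqref{f:area} is the area formula. Finally, $\pi(p)=\pi(p')$ for $\gamma$-a.e.\ $(p,p')$.
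\end{proof}

The proof also shows that the ray with foot $y$ is $\Psi(y,[a,d])$, where
\[
[a,b]=\{t\in\II(y);\ \Psi(y,t)\in X\},\qquad[c,d]=\{t\in\II(y);\ \Psi(y,t)\in Y\}.
\]
Since $\partial_t\Xi<0$ for $z\neq y$, no other ray meets $\Psi(y,(a,d))$.

When studying a single ray we \emph{normalize} it, by an affine change of variables preserving $t$, so that its foot is $0$, $V(0)=0$ and $S(0)=I$. A \emph{blow-up} is then a locally uniform limit of $r^{-2}\big(w(ry)-w(0)-r\pscal{Dw(0)}{y}\big)$ along a sequence $r\to0$. Blow-ups exist, and they have bounded second derivatives.

\begin{defn}\label{d:entire}
Let $a<b<0<c<d$. Let $g$ be positive and Lipschitz on $[a,b]\cup[c,d]$, with $g^{-1/(m+2)}$ convex on both intervals. An \emph{entire solution} is a function $\omega$ with $D^2\omega\in L^\infty(\R^m)$ and $\omega(0)=0$, such that the functions $q_t=|y|^2/2+t\omega$ are nonnegative for $t\in[a,d]$ and
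\begin{equation}\label{f:model}
\int_a^bg(t)\,\MA[q_t]\,dt=\int_c^dg(t)\,\MA[q_t]\,dt .
\end{equation}
\end{defn}

Note that $q_t\ge|y|^2/C(t)$ for $a<t<d$.

\begin{prop}\label{p:blow}
Every blow-up at a proper ray is an entire solution, with $g(t)=|f(0,t)|$. If $X$ and $Y$ are strictly convex, a ray which is not proper meets each of them in a single boundary point.
\end{prop}

\begin{proof}
In both situations $(0,t)$ is interior to $X\cup Y$ for $t\in(a,b)\cup(c,d)$. Let $\omega$ be a blow-up. By \eqref{f:Xi2}, $q_t\ge0$ for $t\in[a,d]$. For $\zeta\in C_c(\R^m)$, Proposition~\ref{p:eq} gives
\[
\iint f(rx,t)\,\zeta\big(\pi(rx,t)/r\big)\,dx\,dt=0 .
\]
Since $V$ is Lipschitz near $0$, the integrand is supported in a fixed bounded set. If $t\notin[a,b]\cup[c,d]$, it vanishes for small $r$, because the conditions $t\in\II(y)$ and $\Psi(y,t)\in X\cup Y$ are closed in $y$.

Let $t\in(c,d)$, $z=\pi(rx,t)$ and $\ell=\min\{|z|,1\}$. Comparing the minimum point $z$ with $0$, and using \eqref{f:Xi1} and $\Xi(0,z,d)\ge0$, we get
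\[
0\ge\Xi(0,z,t)-Cr|x|\ell\ge(d-t)\ell^2/C-Cr|x|\ell .
\]
So $z/r$ is bounded, and by Taylor's formula its limit points minimize $q_t-\pscal{x}{\cdot}$. The same holds for $t\in(a,b)$. The minimum point is unique for a.e.\ $x$, and dominated convergence gives \eqref{f:model}. In particular $a<b$ if and only if $c<d$, which proves the second statement.
\end{proof}

\section{A second derivative estimate}\label{s:pog}

We show here that all the rays of an entire solution reach a definite depth in the source.

\begin{thm}\label{t:pog}
If $\omega$ is an entire solution, then $q_s$ is convex for some $s\in(a,b)$.
\end{thm}

This plays the role of Pogorelov's estimate. Since the equation cannot be differentiated, we compare the solution with an envelope, in the spirit of \cite{ALL}, and we use the solution itself as a sliding paraboloid, in the spirit of \cite{CG}.

We first move the reference hyperplane to time $b$. For $t\in(a,d)\setminus\{0\}$ let $W_t(x)$ be the minimum if $t>0$, and the maximum if $t<0$, of $y\mapsto\omega(y)+|x-y|^2/(2t)$. By the semigroup property of these Hopf--Lax formulas,
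\begin{equation}\label{f:HL}
W_t(x')-W_s(x)\le\frac{|x'-x|^2}{2(t-s)}\qquad(s<t).
\end{equation}
Write $y_t=y+tD\omega(y)$. Equality holds in \eqref{f:HL} if $x=y_s$, $x'=y_t$ and $y\in\mathcal C(q_s)\cap\mathcal C(q_t)$.

\begin{lem}\label{l:front}
The function $\phi=|x|^2/2+(c-b)W_b$ is convex, and $c_0|x|^2\le\phi\le C_0|x|^2$ for some $c_0,C_0>0$. Change time affinely so that $a,b,c,d$ become $a',0,1,d'$, and set $\phi_t=(1-t)|x|^2/2+t\phi$. Then
\begin{equation}\label{f:front}
\int_{a'}^0g\,\MA[\phi_t]\,dt=\int_1^{d'}g\,\MA[\phi_t]\,dt .
\end{equation}
\end{lem}

\begin{proof}
We argue in the old time variable, in which $\phi_t$ reads $\hat q_t=|x|^2/2+(t-b)W_b$. The sets $\mathcal C(q_t)$ shrink as $t$ moves away from $0$. Hence the measure \eqref{f:model} is concentrated on $\mathcal C(q_b)\cap\mathcal C(q_c)$. In other words, for a.e.\ $t\in(a,b)\cup(c,d)$, almost every $x$ has the form $y_t$ with $y\in\mathcal C(q_t)\cap\mathcal C(q_b)\cap\mathcal C(q_c)$. By the equality case of \eqref{f:HL}, $y_b$ minimizes $\hat q_t-\pscal{x}{\cdot}$. Applied to $y=0$, the same remark gives $\hat q_t\ge\hat q_t(0)=0$ for all $t\in(a,d)$, whence the bounds on $\phi$. It follows that $\MA[\hat q_t]$ is the image of $\MA[q_t]$ under $y\mapsto y_b$, and \eqref{f:front} holds.

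By \eqref{f:HL} with $t=c$, for a.e.\ $s<b$ the function $|x|^2/2+(c-s)W_s$ has a supporting plane at almost every point. So it is convex, and we let $s\to b$.
\end{proof}

From now on we use the new time variable. Let $\RR_-(M,k)$ and $\RR_+(M,k)$ be the integrals of
\[
g(t)\,\detp\big((1-t)I+tM\big)\,\one_{\{1-t+tk>0\}}
\]
over $(a',0)$ and $(1,d')$ respectively. Both are continuous. The function $\RR_-$ is positive and nonincreasing, and $\RR_+$ is nondecreasing. For $t<0$ the function $\phi_t$ is semiconcave. By (M2), the measure \eqref{f:front} is therefore absolutely continuous, with density
\begin{equation}\label{f:frontae}
\RR_-(D^2\phi,\oD\phi)=\RR_+(D^2\phi,\uD\phi)\qquad\text{a.e.}
\end{equation}
In particular $D^2\phi>0$ a.e. All these properties are preserved by the rescalings $r^{-2}\phi(r\,\cdot)$. In the rest of the section, constants depend on $\phi$ only through $g,a',d',c_0,C_0$.

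\begin{lem}\label{l:ac}
For all $R,\eta>0$ there is $C$ such that
\[
\MA[\phi](E)\le\eta+C\int_E\RR_-(D^2\phi,\oD\phi)\,dx
\]
for every Borel set $E\subset B_R$. In particular $\MA[\phi]$ is absolutely continuous.
\end{lem}

\begin{proof}
By (M3), the measures $\nu_t=\MA[\phi_t/t]=t^{-m}\MA[\phi_t]$ decrease with $t\ge1$. By (M1) they converge weakly to $\MA[\phi]$ as $t\downarrow1$. The convergence is uniform over the compact family of convex functions lying between $c_0|x|^2$ and $C_0|x|^2$. Choose $t>1$ with $(\nu_1-\nu_t)(B_R)\le\eta$, and observe that $\nu_t\le C\int_1^tg\,\MA[\phi_s]\,ds$.
\end{proof}

Fix $\Lambda>\max\{1,2C_0\}$, and set
\[
p=\Lambda|x|^2/2-\phi,\qquad\tilde\phi=\Lambda|x|^2/2-p^{**}.
\]
Then $\phi\le\tilde\phi\le C_0|x|^2$. Moreover $\tilde\phi$ is convex, being the supremum of the functions $\sum\lambda_i(\phi(x+z_i)-\Lambda|z_i|^2/2)$ over the convex combinations with $\sum\lambda_iz_i=0$.

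\begin{lem}\label{l:env}
If $\tilde\phi$ is twice differentiable at $x$ and $\tilde\phi(x)>\phi(x)$, then at $x$
\[
\oD\tilde\phi=\Lambda,\qquad\RR_-(D^2\tilde\phi,\Lambda)\le\RR_+(D^2\tilde\phi,\uD\tilde\phi).
\]
\end{lem}

\begin{proof}
\emph{Step 1.} The ratio
\[
\mathcal N(B,\beta)=\frac{\RR_-(\Lambda I-B,\Lambda)}{\RR_+(\Lambda I-B,\Lambda-\beta)}\in(0,+\infty]
\]
is continuous and nondecreasing. We claim that, for $B>0$ and $\beta>0$, it is a convex function of $(B^{-1},\beta^{-1})$. Put
\[
N=(\Lambda-1)B^{-1}-I,\qquad\nu=(\Lambda-1)\beta^{-1}-1,\qquad s=1+(\Lambda-1)t .
\]
Then $(1-t)I+t(\Lambda I-B)=(\Lambda-1)^{-1}B(I+sN)$, and likewise for $\beta$ and $\nu$. The numerator of $\mathcal N$ involves only values $s\in(0,1)$, and the denominator only values $s'\ge\Lambda$. For $s\in(0,1)$ we have $I+sN>0$ and
\[
I+s'N=(I+sN)\big(I+(s'-s)N_s\big),\qquad N_s:=s^{-1}\big(I-(I+sN)^{-1}\big).
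\]
The map $N\mapsto N_s$ is matrix concave, and the analogous map $\nu\mapsto\nu_s$ is concave. Hence $\mathcal N$ is an integral in $s$, with a nonnegative weight, of functions $1/\Phi_s(N_s,\nu_s)$, where each $\Phi_s$ has the form \eqref{f:Phi} in the variable $s'-s$. By Lemma~\ref{l:conv}, $1/\Phi_s$ is convex and nonincreasing, and the claim follows.

\emph{Step 2.} Let $l$ be the supporting affine function of $p^{**}$ at $x$, and let $\bar p=p-l\ge0$. We can write $x=\sum\lambda_ix_i$, a convex combination with positive weights of at least two distinct zeros of $\bar p$. In particular $\uD p^{**}(x)=0$, which is the first assertion.

Let $\tilde B=D^2p^{**}(x)\ge0$ and $\delta>0$. Since $\sum\lambda_i\bar p(z_i)\ge(p^{**}-l)(\sum\lambda_iz_i)$, the semiconcave function
\[
(z_i)_i\mapsto\sum\lambda_i\bar p(z_i)-\tfrac12\tilde B\Big[\sum\lambda_i(z_i-x_i)\Big]+\delta\sum|z_i-x_i|^2
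\]
has a strict minimum at $(x_i)_i$ in a ball of some radius $2r$. By Jensen's lemma, small linear perturbations of it have minimum points $(z_i)_i$ in that ball, arbitrarily close to $(x_i)_i$, such that $\phi$ is twice differentiable and \eqref{f:frontae} holds at every $z_i$. There
\[
\sum\lambda_iD^2p(z_i)[\xi_i]\ge\tilde B\Big[\sum\lambda_i\xi_i\Big]-2\delta\sum|\xi_i|^2 .
\]
Moving one variable at a time, we find $\Delta_zp(z_i)\ge-2\delta/\lambda_i$ for $|z|\le r$. The same bound holds for $|z|\ge r$ if $z_i$ is close enough to $x_i$. Indeed $\bar p\ge0$, while $\bar p(z_i)$ and, by semiconcavity, $D\bar p(z_i)$ tend to $0$ as $z_i\to x_i$. Thus $\oD\phi(z_i)\le\Lambda+2\delta/\lambda_i$. Also $\oD p(z_i)\le\Lambda$, because $\phi$ is convex.

Let $\delta\to0$ and $z_i\to x_i$. Along a subsequence, $D^2p(z_i)\to B_i\ge0$ and $\oD p(z_i)\to\beta_i\ge0$, with
\[
\mathcal N(B_i,\beta_i)\le1,\qquad
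\tilde B\Big[\sum\lambda_i\xi_i\Big]\le\sum\lambda_iB_i[\xi_i],\qquad
\bar p(x_i+\xi_i)\le\tfrac12\beta_i|\xi_i|^2 .
\]
Minimizing over the $\xi_i$ with $\sum\lambda_i\xi_i$ fixed, we get for every $\eta>0$
\[
\tilde B\le\Big(\sum\lambda_i(B_i+\eta I)^{-1}\Big)^{-1},\qquad
\oD p^{**}(x)\le\Big(\sum\lambda_i(\beta_i+\eta)^{-1}\Big)^{-1}.
\]
By Step 1, $\mathcal N(\tilde B,\oD p^{**}(x))\le\sum\lambda_i\mathcal N(B_i+\eta I,\beta_i+\eta)$. Letting $\eta\to0$ we see that the left-hand side is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pog}]
We claim that $\tilde\phi=\phi$ for $\Lambda$ large. Suppose that
\[
\eps:=\sup_{x\ne0}(\tilde\phi-\phi)/\phi>0 .
\]
The constants below depend neither on $\eps$ nor on $\Lambda$. After rescaling, there is a unit vector $x_0$ with $(\tilde\phi-\phi)(x_0)\ge\eps c_0/2$. Let
\[
\lambda=1+2\eps,\qquad\psi=\lambda\phi-\tilde\phi\ge\eps\phi .
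\]
The Legendre transform $\phi^*$ is locally Lipschitz, with controlled constants. So there is a ball of fixed radius, centred at a point of $\partial\phi(x_0)$, on which
\[
\phi(x_0)-\pscal{\xi}{x_0}+\phi^*(\xi)<c_0/4 .
\]
For $\xi$ in this ball, $\psi-2\eps\pscal{\xi}{\cdot}$ is less than $-2\eps\phi^*(\xi)$ at $x_0$, and is at least $-2\eps\phi^*(\xi)$ on $\{\tilde\phi=\phi\}$. Its minimum points therefore lie in $\{\tilde\phi>\phi\}$. They also lie in a fixed ball $B_R$, because $\psi\ge\eps\phi$ and $\psi(0)=0$. By (M3) and Lemma~\ref{l:ac}, $\MA[\psi]\le\MA[\lambda\phi]$ is absolutely continuous. Hence
\begin{equation}\label{f:abp}
\eps^m\le C\int_E\det D^2\psi\,dx,\qquad E:=\mathcal C(\psi)\cap\{\tilde\phi>\phi\}\cap B_R .
\end{equation}

At a.e.\ point of $E$ we have $\Delta_z\tilde\phi\le\lambda\Delta_z\phi$ for all $z$. With $M=D^2\phi$ and $\tilde M=D^2\tilde\phi$, Lemma~\ref{l:env} then gives
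\[
0<\tilde M\le\lambda M,\qquad\uD\tilde\phi\le\lambda\uD\phi,\qquad\Lambda\le\lambda\oD\phi .
\]
The substitutions $\tau=t/(t-1)$ and $\tau=(t-1)/t$ give
\begin{align*}
\RR_-(M,k)&=\int_0^{\tau_1}g_1(\tau)\detp(I-\tau M)\one_{\{\tau k<1\}}\,d\tau,\\
H(M,k):=\frac{\RR_+(M,k)}{\det M}&=\int_0^{\tau_2}g_2(\tau)\detp(I-\tau M^{-1})\one_{\{\tau<k\}}\,d\tau,
\end{align*}
with $\log g_1$ and $\log g_2$ Lipschitz. Thus $H$ is nondecreasing. Rescaling $\tau$, we find
\[
\RR_-(\lambda M,\lambda k)\ge\lambda^{-C}\RR_-(M,k),\qquad H(\lambda M,\lambda k)\le\lambda^CH(M,k).
\]
By Lemma~\ref{l:env} and \eqref{f:frontae},
\[
\det\tilde M\ge\frac{\RR_-(\tilde M,\Lambda)}{H(\tilde M,\uD\tilde\phi)}\ge\frac{\RR_-(\lambda M,\lambda\oD\phi)}{H(\lambda M,\lambda\uD\phi)}\ge\lambda^{-2C}\det M .
\]
Minkowski's determinant inequality now yields
\[
\det D^2\psi=\det(\lambda M-\tilde M)\le(\lambda-\lambda^{-2C/m})^m\det M\le C\eps^m\det M .
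\]
So \eqref{f:abp} gives $\MA[\phi](E)\ge1/C$. On the other hand $\lambda\le1+2C_0/c_0$, so that $\RR_-(M,\oD\phi)\le C/\oD\phi\le C/\Lambda$ a.e.\ on $E$. For large $\Lambda$ this contradicts Lemma~\ref{l:ac}, and the claim is proved.

We return to the old time variable. By the claim, $W_b$ has bounded second derivatives. Hence $|x|^2/2+(s-b)W_b$ is convex for some $s\in(a,b)$. Given $x$, let $y$ be a maximum point in the definition of $W_b(x)$. Then $x=y_b$ and $DW_b(x)=D\omega(y)$. The semigroup property and this convexity give
\[
W_s(y_s)=W_b(x)+\tfrac{s-b}2|D\omega(y)|^2=\omega(y)+\tfrac s2|D\omega(y)|^2,
\]
which means that $y\in\mathcal C(q_s)$. The map $x\mapsto y=x-b\,DW_b(x)$ is onto, because it is the gradient of a uniformly convex function (recall that $0<-b<c-b$). Therefore $\mathcal C(q_s)=\R^m$.
\end{proof}

\section{A Liouville type result}\label{s:liou}

We can now describe the behaviour of entire solutions at infinity.

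\begin{thm}\label{t:liou}
Let $\omega$ be an entire solution. Every locally uniform limit of $\omega_R=R^{-2}\omega(R\,\cdot)$ along a sequence $R\to\infty$ is a quadratic polynomial.
\end{thm}

We need a weak Harnack inequality which involves only \emph{global} contact with paraboloids. Its proof adapts ideas of Savin \cite{Sa} and Mooney \cite{Mo}.

\begin{lem}\label{l:H}
Let $K=\overline B_3$ or $K=\R^m$, and let $\kappa\ge1$. Let $h_k\ge0$ be continuous and semiconcave on $K$, and let $0\le\delta_k\to0$ in $L^m(B_2)$. Assume that, for each $\lambda>0$, for all large $k$ and a.e.\ $y\in B_2$,
\[
\Delta_zh_k(y)\ge-\lambda\ \text{ whenever }y+z\in K\quad\Longrightarrow\quad D^2h_k(y)\le(\kappa\lambda+\delta_k(y))I .
\]
If $\inf_{B_1}h_k\to0$, then $h_k\to0$ in measure in $B_1$.
\end{lem}

\begin{proof}
\emph{Step 1: $\inf_Bh_k\to0$ for every ball $B\subset B_2$.} Otherwise, along a subsequence, the function $h_*(y)=\liminf_{k\to\infty,\,y'\to y}h_k(y')$ is positive somewhere in $B_2$ and vanishes somewhere in $B_2$. Then there is a ball $B_r(x_0)\subset\{h_*>0\}$ with $B_{2r}(x_0)\subset B_2$ and with a zero of $h_*$ on its boundary.

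Let $\eta=r/(12\kappa)$. Define a $C^{1,1}$ function $\psi$ of $s=|y-x_0|$ as follows: $\psi(r)=0$; $\psi'(s)=s-r-2\eta$ on the shell $|s-r|\le\eta$; and $\psi'(s)/s$ is constant on each side of the shell. Then $D^2\psi\ge-I/(2\kappa)$ everywhere, and $D^2\psi$ has the eigenvalue $1$ in the shell.

Fix $\eps>0$ small. For large $k$ we have $h_k-\eps\psi\ge(1+|y|^2)/C$ off the shell, while $\min(h_k-\eps\psi)\le o(1)$ along a subsequence. So the shell has measure at least $1/C$ for $\MA[h_k-\eps\psi]$. At a.e.\ contact point in the shell, the hypothesis gives $\eps D^2\psi\le D^2h_k\le(\eps/2+\delta_k)I$. Hence $\delta_k\ge\eps/2$ and $0\le D^2(h_k-\eps\psi)\le3\delta_kI$ there. By (M2), $1/C\le\int_{B_2}(3\delta_k)^m\to0$, a contradiction.

\emph{Step 2.} Let $\Gamma_\lambda$ and $A_\lambda$ be the convex envelope and the contact set of $h_k+\lambda|y|^2/2$. Clearly $A_\lambda\subset A_{2\lambda}$. By Step 1, $\Gamma_\lambda\to\lambda|y|^2/2$ locally uniformly in $B_2$. By (M1), the measures $\MA[\Gamma_{2\lambda}]$ and $\MA[\Gamma_\lambda+\lambda|y|^2/2]$ have the same weak limit in $B_2$. The first has density $\one_{A_{2\lambda}}\det(D^2h_k+2\lambda I)$. The second is at least $\one_{A_\lambda}\det(D^2h_k+2\lambda I)+\lambda^m\one_{K\setminus A_\lambda}$. Thus, for $0\le\zeta\in C_c(B_2)$,
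\[
\lambda^m\int_{K\setminus A_\lambda}\zeta\le\int_{A_{2\lambda}\setminus A_\lambda}\zeta\,(4\kappa\lambda+\delta_k)^m+o(1).
\]
It follows that $\limsup_k\int_{K\setminus A_\lambda}\zeta$ is multiplied by at most $1-(4\kappa)^{-m}$ when $\lambda$ is doubled. So it tends to $0$ as $\lambda\to\infty$. On $A_\lambda\cap B_1$ we have $h_k=\Gamma_\lambda-\lambda|y|^2/2\to0$ uniformly.
\end{proof}

Let $\omega$ be an entire solution, and let $\Phi_-$, $\Phi_+$ be defined by \eqref{f:Phi} on $[a,b]$, $[c,d]$ respectively. By (M2), equation \eqref{f:model} reads
\begin{equation}\label{f:theta}
\theta:=1/\Phi_-(D^2\omega,\oD\omega)=1/\Phi_+(D^2\omega,\uD\omega)\qquad\text{a.e.}
\end{equation}
With $s$ as in Theorem~\ref{t:pog} we have $1/\theta\ge\int_s^bg(t)(1-t/s)^mdt$. Hence $\theta_0:=\operatorname{ess\,sup}\theta$ is finite.

By Lemma~\ref{l:conv}, $1/\Phi_+$ is convex and nonincreasing. Changing the signs of $t$, $A$ and $\mu$, we see that $1/\Phi_-$ is convex and nondecreasing. The arguments in \eqref{f:theta} range in compact sets on which $\Phi_\pm\ge1/\theta_0$. Near these sets $1/\Phi_\pm$ are Lipschitz, and on them $\Phi_\pm(A\pm N,\mu)\ge(1+\tr N/C)\,\Phi_\pm(A,\mu)$ for $N\ge0$. So the subgradients of $1/\Phi_-$, and the opposites of those of $1/\Phi_+$, are there pairs $(\mathsf a,k)$ with $\kappa_0^{-1}I\le\mathsf a\le\kappa_0I$ and $0\le k\le\kappa_0$, for a constant $\kappa_0$. With such pairs and $z\ne0$ we form the operators
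\begin{equation}\label{f:L}
L\psi=\tr(\mathsf aD^2\psi)+k\,\Delta_z\psi .
\end{equation}
Taking all the supporting planes over those compact sets, and all $z$, we obtain two operators
\[
\QQ\psi=\sup_\alpha(L_\alpha\psi+c_\alpha),\qquad\PP\psi=\sup_\beta(c_\beta-L_\beta\psi),
\]
with bounded constants $c_\alpha,c_\beta$, such that
\begin{equation}\label{f:QP}
\QQ\omega=\PP\omega=\theta\qquad\text{a.e.}
\end{equation}
They are convex, and invariant under translations and under $\psi\mapsto\psi_R$. Let $\MM h$ be the infimum of $Lh$ over all the operators \eqref{f:L}. Then, for a suitable $\kappa$ and all $\lambda,e\ge0$, we have pointwise
\begin{gather}
\QQ(\psi+h)\ge\QQ\psi+\MM h,\qquad\PP(\psi+h)\le\PP\psi-\MM h,\label{f:ell1}\\
\uD h\ge-\lambda,\quad\MM h\le e\quad\Longrightarrow\quad D^2h\le\kappa(\lambda+e)I.\label{f:ell2}
\end{gather}

The operator $\QQ-\PP$ is the sum of a convex and a concave elliptic operator. For smooth solutions of local equations of this type, the convex part is a subsolution of the linearized equation (see Collins \cite{Co}, who builds on \cite{CY}). Our solution is only $C^{1,1}$. We therefore approximate $\theta$ by difference quotients of the Nisio semigroup \cite{Ni} generated by $\QQ$.

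\begin{prop}\label{p:theta}
As $R\to\infty$, $\theta(R\,\cdot)\to\theta_0$ in $L^m_{loc}(\R^m)$.
\end{prop}

\begin{proof}
Let $\TT$ be the class of smooth functions with bounded second and third derivatives. For $\psi\in\TT$ the functions $L\psi$ are uniformly bounded and Lipschitz, and so are $\QQ\psi$ and $\PP\psi$. We need two remarks.

(i) \emph{If $\psi\in\TT$ and $\omega-\psi$ has a global maximum at $y$, then $\QQ\psi(y)\ge\PP\psi(y)$.} To see this, add $\delta|\cdot-y|^2$ to $\psi$, use Jensen's lemma to move the maximum to a point where \eqref{f:QP} holds, and let $\delta\to0$.

(ii) \emph{Let $U-\omega$ be bounded and Lipschitz, let $U$ be twice differentiable at $y$, and let $\delta>0$. Then there are $\psi^\pm\in\TT$ with $0\le\pm(\psi^\pm-U)\le2\delta|\cdot-y|^2$. In particular $|L\psi^\pm(y)-LU(y)|\le C\delta$ for all $L$.} To see this, glue the Taylor polynomial of $U$ near $y$ to a fine mollification of $U$ by a cutoff function, and add $\pm\delta|\cdot-y|^2$.

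\emph{Step 1: the least supersolution.} Each $L$ generates a semigroup $e^{sL}$ of convolutions with probability measures (a Gaussian convolved with a compensated Poisson law). Put
\[
E^\alpha_s\psi=e^{sL_\alpha}\psi+sc_\alpha,\qquad E^\beta_s\psi=e^{sL_\beta}\psi-sc_\beta .
\]
These operators are affine and order preserving, and they all commute.

Call \emph{supersolution} a family $(F(t))_{t\ge0}$ of upper semicontinuous functions, of at most quadratic growth, with $F(t+s)\ge E^\alpha_sF(t)$ for all $\alpha,s,t$. One example is $\omega+\theta_0t$. Another is
\begin{equation}\label{f:super}
\psi+t\chi+Ct^2,
\end{equation}
where $\psi\in\TT$, $\chi\ge\QQ\psi$ is bounded with bounded derivatives of all orders, and $C$ is large. Note that $\chi$ can be taken uniformly close to $\QQ\psi$.

Let $U(t)$ be the infimum of all supersolutions with $F(0)\ge\omega$. It is a supersolution, and $\omega-Ct\le U(t)\le\omega+\theta_0t$. Supersolutions can be concatenated in time, so that
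\begin{equation}\label{f:dpp}
U(t+s)\le F(s)\quad\text{for every supersolution $F$ with }F(0)\ge U(t).
\end{equation}
By \eqref{f:dpp} and minimality, $-Cs\le U(t+s)-U(t)\le\theta_0s$. Minimality also gives
\[
2U(t)\le U(t)(\cdot+z)+U(t)(\cdot-z)+C|z|^2 .
\]
Hence $U(t)$ is semiconvex, and the bounded function $U(t)-\omega$ is Lipschitz.

\emph{Step 2: $Z(t):=E^\beta_tU(t)\ge\omega$ for every $\beta$.} By commutation, $Z(t+s)\ge E^\alpha_sE^\beta_sZ(t)$ for all $\alpha$. This inequality is inherited by a mollification $Z_\eta$ of $Z$ in space and (forward) time. So $Z_\eta(t)\in\TT$ and
\[
\partial_tZ_\eta\ge\QQ Z_\eta+L_\beta Z_\eta-c_\beta\ge\QQ Z_\eta-\PP Z_\eta .
\]
On a bounded time interval the function $\omega-Z_\eta-\delta|y|^2-C'\delta t$ attains its maximum. If this happened at a positive time, (i) would give $-C'\delta\ge\partial_tZ_\eta\ge-C\delta$, which is false for $C'$ large. Thus the maximum is attained at $t=0$. We conclude by letting $\delta\to0$ and then $\eta\to0$.

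\emph{Step 3: $\QQ U(t)\ge\PP U(t)$ a.e.} By Step 2, $t\mapsto E^\beta_sU(t+s)$ is a supersolution starting above $\omega$. Hence $U(t)\le E^\beta_sU(t+s)$. Let $\psi\in\TT$ and $\psi\ge U(t)$, with equality at $y$. By \eqref{f:super} and \eqref{f:dpp},
\[
\psi(y)\le E^\beta_s(\psi+s\chi+Cs^2)(y)=\psi(y)+s\big(L_\beta\psi(y)-c_\beta+\chi(y)\big)+o(s).
\]
Since $\beta$ and $\chi$ are arbitrary, $\QQ\psi(y)\ge\PP\psi(y)$. Now apply (ii).

\emph{Step 4.} The functions $h_t=\theta_0+(\omega-U(t))/t$ are nonnegative and semiconcave. By Step 3, \eqref{f:QP} and \eqref{f:ell1}, we have $\MM h_t\le0$ a.e. Let $y$ be a point where \eqref{f:QP} holds, and take $\psi^\pm$ from (ii), applied to $\omega$. Then
\[
E^\alpha_t\psi^-\le U(t)\le\psi^++t\chi+Ct^2\qquad\text{for all }\alpha .
\]
It follows that $h_t(y)\to\theta_0-\theta(y)$ as $t\to0$.

Given $R_k\to\infty$, choose such points $y_k\in B_{R_k}$ with $\theta(y_k)\to\theta_0$. Then choose $t_k$ so small that $h_{t_k}(y_k)\to0$ and $(h_{t_k}-\theta_0+\theta)(R_k\,\cdot)\to0$ in measure in $B_1$. By \eqref{f:ell2}, Lemma~\ref{l:H} applies to $h_{t_k}(R_k\,\cdot)$. So $\theta(R_k\,\cdot)\to\theta_0$ in measure in $B_1$. This suffices, because $\theta$ is bounded and the sequence $R_k$ is arbitrary.
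\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:liou}]
Let $\omega_{R_j}\to\omega_\infty$ and $e_j=\theta_0-\theta(R_j\,\cdot)$. Fix $z$ and set
\[
h^j=\tfrac12\omega_{R_j}(\cdot+z)+\tfrac12\omega_{R_j}(\cdot-z)-\omega_{R_j}.
\]
These functions are uniformly bounded, and they converge locally uniformly to the corresponding second difference $h$ of $\omega_\infty$. By convexity, both $\QQ(\omega_{R_j}+h^j)$ and $\PP(\omega_{R_j}+h^j)$ are at most $\theta_0$. By \eqref{f:ell1}, $\MM h^j\le e_j$ and $\MM(-h^j)\le e_j$ a.e.

Let $j=j(k)$ grow so fast that
\[
h_k(y):=h^j(ky)-\inf h+(1+|y|^2)/k\ge0\qquad\text{on }\R^m,
\]
that $|h^j-h|\le1/k$ on $B_k$, and that $k^2e_j(k\,\cdot)\to0$ in $L^m(B_2)$. The last condition can be met by Proposition~\ref{p:theta}. Since $\MM h_k\le k^2e_j(k\,\cdot)+C/k$, Lemma~\ref{l:H} shows that $h(k\,\cdot)\to\inf h$ in measure in $B_1$. In the same way $h(k\,\cdot)\to\sup h$. So $h$ is constant for every $z$, and $\omega_\infty$ is quadratic.
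\end{proof}

\section{A regularity result}\label{s:reg}

We now return to equation \eqref{f:eq}.

\begin{thm}\label{t:reg}
Let $0<\alpha<1$. The function $w$ is of class $C^{2,\alpha}$ in a neighborhood of the foot of every proper ray.
\end{thm}

The proof is an improvement of flatness, modelled on \cite{Sa}. The additional point is the control of the endpoints of the rays. A cut produced by a distant point varies slowly. A cut produced by a nearby point occurs where the Jacobian is already small.

\begin{proof}
Normalize the ray. The set of blow-ups is closed and invariant under $\omega\mapsto\omega_R$. By Proposition~\ref{p:blow} and Theorem~\ref{t:liou}, it contains a quadratic form $A[y]/2$, and $I+tA>0$ for $a<t<d$. Given a small $\delta>0$, let $\eta=\delta^{2/(1-\alpha)}$. We can choose $r_0\le\delta$ and a quadratic polynomial $P_0$ with $D^2P_0=A$ such that
\[
|w-P_0|\le\delta\eta^{2+\alpha}r_0^2\qquad\text{on }B_{2r_0}.
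\]
Put $\eps(\ell)=\delta(\ell/r_0)^\alpha$. Then $\ell\le\eps(\ell)$ for $\ell\le r_0$, and $\ell/r_0\le\delta\eps(\ell)$ for $\ell\le\eta r_0$.

We claim that, for suitable $\vartheta\in(0,1/4)$ and $\delta$, the following holds. For every $x\in B_{\eta r_0}$ and every $r=\vartheta^i\eta r_0$, $i\ge0$, there is a quadratic polynomial $P$ with
\begin{equation}\label{f:camp}
|w-P|\le\eps(r)r^2\qquad\text{on }B_r(x).
\end{equation}
By Campanato's criterion, this proves the theorem.

For $i=0$ we can take $P=P_0$. The number $\vartheta$ will be chosen at the end. Suppose that the claim fails along a sequence $\delta\to0$. For each $\delta$ take $x$, $r$ and $P$ such that \eqref{f:camp} holds at all scales down to $r$, with polynomial $P$ at scale $r$, and cannot be satisfied at scale $\vartheta r$. Write $\eps=\eps(r)$. Below, $o(1)$ refers to $\delta\to0$. Summing the differences of consecutive polynomials, and interpolating with the $C^{1,1}$ bound on $w$, we get $|D^2P-A|\le C\delta$ and
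\begin{equation}\label{f:tail}
|w-P|\le C\eps(\ell)\ell^2\ \text{ on }B_\ell(x)\quad(r\le\ell\le r_0),\qquad|Dw-DP|\le C\sqrt\eps\,r\ \text{ on }B_r(x).
\end{equation}

We only consider times with $t_0\le|t|\le t_1$, since $f$ vanishes at the others. Set
\[
\bar f(t)=f(\Psi(x,t)),\qquad\Sigma_t=S(x)+tD^2P .
\]
The entry and exit times of a line through the interior of a convex body depend in a locally Lipschitz way on the line. Hence
\begin{equation}\label{f:fl}
\int|f(\Psi(y,t))-\bar f(t)|\,dt\le Cr=o(\eps)\qquad\text{for }y\in B_r(x).
\end{equation}
Moreover $\frac{d}{dt}(\Sigma_t/t)\le-I/C$. So the set $\{t;\ |\lmin(\Sigma_t)|\le\sigma\}$ has measure at most $C\sigma$. Also, if $\lmin(\Sigma_t)\le\sigma$, then $\detp\Sigma_{t'}\le C\sigma$ whenever $t'/t\ge1$.

\emph{Step 1: distant cuts.} Let $N=\eps^{-1/3}$, and note that $Nr\le r_0$. For $y\in B_r(x)$ let $\II^*(y)\supset\II(y)$ be the set of times at which no point outside $B_{Nr}(x)$ cuts $y$. If $z$ cuts $y$ at time $t$, and $\ell=|z-x|\in[Nr,r_0]$, then \eqref{f:Xi2} and \eqref{f:tail} give
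\begin{equation}\label{f:focal}
\lmin(\Sigma_t)\le C\big(\eps(\ell)+\sqrt\eps\,r/\ell\big).
\end{equation}

Let $y,y'\in B_r(x)$ and $t\in\II^*(y')\setminus\II^*(y)$. Let $z$, with $\ell=|z-x|\ge Nr$, cut $y$ at time $t$. By Lemma~\ref{l:cut}, the part of $\II^*(y')$ beyond $t$ has length at most $Cr/\min\{\ell,1\}$. If $\ell\ge r_0$, this is at most $C\delta\eps$. If $\ell\le r_0$, the integral of $\detp\Sigma_{t'}$ over that part is at most
\[
C\,\frac r\ell\Big(\eps(\ell)+\sqrt\eps\,\frac r\ell\Big)\le C\eps\big(N^{\alpha-1}+\eps^{1/6}\big).
\]
Therefore, with $\II^*=\II^*(x)$, we have uniformly in $y\in B_r(x)$
\begin{equation}\label{f:far}
|\II^*(y)\mathbin{\triangle}\II^*|=o(1),\qquad\int_{\II^*(y)\triangle\II^*}\detp\Sigma_t\,dt=o(\eps).
\end{equation}

Every compact subset of $(a,b)\cup(c,d)$ lies in $\II^*$ for small $\delta$. Indeed, cuts with $\ell\le r_0$ are excluded by \eqref{f:focal}, since $\Sigma_t\to I+tA>0$. Cuts with $\ell\ge r_0$ are excluded by Lemma~\ref{l:cut} with $y=x$, $y'=0$ and $t'\in\{a,d\}$, since $|x|\le\eta r_0$.

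Define
\[
F(M)=\int_{\II^*}\bar f(t)\detp(\Sigma_t+\eps tM)\,dt,\qquad
\mathsf a=\int_{\II^*\cap\{\Sigma_t>0\}}t\bar f(t)\operatorname{cof}\Sigma_t\,dt .
\]
For bounded $M$ we have $F(M)=F(0)+\eps\tr(\mathsf aM)+O(\eps^2)$. Since $t\bar f(t)\ge0$, for small $\delta$ we have $\kappa_1^{-1}I\le\mathsf a\le\kappa_1I$, with $\kappa_1$ independent of $\vartheta$.

\emph{Step 2: nearby cuts.} Let $h(\xi)=(w-P)(x+r\xi)/(\eps r^2)$. Then $|h|\le1$ on $B_1$, and $|h|\le C(1+|\xi|)^{2+\alpha}$ on $B_N$. Fix $\lambda,s,C_1>0$. Let $\xi\in B_1$ be such that $w$ is twice differentiable and \eqref{f:eq} holds at $y=x+r\xi$. Assume that
\begin{equation}\label{f:touch}
\Delta_\zeta h(\xi)\ge-\lambda\ \text{ for }|\zeta|\le s,\qquad M\le D^2h(\xi),\qquad|M|\le C_1 .
\end{equation}
We show that, uniformly in $\xi$ and $M$,
\begin{equation}\label{f:lin}
F(0)/\eps+\tr(\mathsf aM)\le o(1).
\end{equation}

By \eqref{f:touch} and the bounds on $h$, we have $|Dh(\xi)|\le C$, and $\Delta_\zeta h(\xi)\ge-CN$ whenever $\xi+\zeta\in B_N$. Suppose that a point of $B_{Nr}(x)$ cuts $y$ at a time $t>0$. Then \eqref{f:Xi2} gives $\lmin(\Sigma_t)\le C\eps N=C\eps^{2/3}$. So the integral of $\detp(\Sigma_t+\eps tM)$ over the positive times in $\II^*(y)\setminus\II(y)$ is $O(\eps^{4/3})$. At negative times $\bar f\le0$. Using \eqref{f:eq}, \eqref{f:fl} and $t\bar f\ge0$, then these two remarks, and finally \eqref{f:far}, we obtain
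\begin{align*}
0&\ge\int_{\II(y)}\bar f\,\detp(\Sigma_t+\eps tM)\,dt-o(\eps)\\
&\ge\int_{\II^*(y)}\bar f\,\detp(\Sigma_t+\eps tM)\,dt-o(\eps)\ge F(M)-o(\eps).
\end{align*}
This is \eqref{f:lin}. Exchanging the roles of positive and negative times, we get the same statement for $-h$, with $-F(0)$ in place of $F(0)$.

\emph{Step 3: compactness.} Apply Jensen's lemma to $\pm h+16|\xi|^2$ on $\overline B_1$, and use \eqref{f:lin} with $M=-32I$. This shows that $F(0)/\eps$ is bounded, independently of $\vartheta$. Hence so is
\[
\hat h=h+\frac{F(0)}{2\eps\tr\mathsf a}\,|\xi|^2\qquad\text{on }B_1 .
\]
For both $\hat h$ and $-\hat h$, condition \eqref{f:touch} implies $\tr(\mathsf aM)\le o(1)$. Take $M=-\lambda I+(\kappa+1)\lambda\,e\otimes e$, where $e$ is a unit eigenvector for the largest eigenvalue of the Hessian and $\kappa=\kappa(\kappa_1)$ is large. We deduce that, for fixed $\lambda,s$ and small $\delta$, at a.e.\ $\xi\in B_1$,
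\begin{equation}\label{f:class}
\pm\Delta_\zeta\hat h(\xi)\ge-\lambda\ \text{ for }|\zeta|\le s\quad\Longrightarrow\quad\pm D^2\hat h(\xi)\le\kappa\lambda I .
\end{equation}

Along a subsequence, the graphs of $\hat h$ over $\overline B_{3/4}$ converge in the Hausdorff distance. Let $\mu_-\le\mu_+$ be the extreme heights of the limit set over a point $\xi_0\in\overline B_{1/2}$. Let $\sigma\to0$ sufficiently slowly as $\delta\to0$. Then the infima of $\hat h$ on $B_\sigma(\xi_0)$ and on $B_{3\sigma}(\xi_0)$ both tend to $\mu_-$. By \eqref{f:class}, Lemma~\ref{l:H} with $K=\overline B_3$ applies to $\hat h(\xi_0+\sigma\,\cdot)-\inf_{B_{3\sigma}(\xi_0)}\hat h$. So $\hat h(\xi_0+\sigma\,\cdot)\to\mu_-$ in measure in $B_1$. In the same way it converges to $\mu_+$, so that $\mu_-=\mu_+$.

Hence $\hat h$ converges uniformly on $\overline B_{1/2}$ to a continuous function $h_\infty$. We may assume that $\mathsf a\to\mathsf a_\infty$. By Jensen's lemma and Step 2, $h_\infty$ is a viscosity solution of $\tr(\mathsf a_\infty D^2h_\infty)=0$. It therefore differs from a quadratic polynomial by at most $C_2\vartheta^3$ on $B_\vartheta$, with $C_2$ independent of $\vartheta$. Choose $\vartheta$ with $C_2\vartheta^3\le\vartheta^{2+\alpha}/2$. Then \eqref{f:camp} can be satisfied at scale $\vartheta r$ for small $\delta$, a contradiction.
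\end{proof}

\section{Regularity of the transport}\label{s:main}

We can now prove the result announced in the Introduction.

\begin{thm}\label{t:main}
Let $n\ge2$ and assume {\rm(H1)--(H3)}. Let $u$ be a Kantorovich potential, and let $G$ be the union of the proper rays without their endpoints. Then the following hold for every $\alpha\in(0,1)$.
\begin{itemize}
\item[(i)] $G$ is open, it contains almost all of $X\cup Y$, and $u\in C^{2,\alpha}_{loc}(G)$.
\item[(ii)] All optimal plans have the same transport density $v$. It is a function which vanishes outside $G$, and is positive and of class $C^{0,\alpha}_{loc}$ in $G$. The pair $(u,v)$ solves \eqref{f:syst}.
\item[(iii)] The monotone optimal map $T$ is a homeomorphism of $G\cap\inte X$ onto $G\cap\inte Y$, and $T$, $T^{-1}$ are of class $C^{0,\alpha}_{loc}$.
\item[(iv)] If $X$ and $Y$ are strictly convex, then $v$ is continuous in $\R^n$, and every interior point of $X\cup Y$ outside $G$ is an endpoint of a ray.
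\end{itemize}
\end{thm}

One more estimate on the cut times is needed.

\begin{lem}\label{l:tau}
Near the foot of a proper ray, the functions $\tau_\pm$ are continuous, and the functions
\[
\mathfrak m_\pm(y,t)=\int_t^{\tau_\pm(y)}f(\Psi(y,s))\,J(y,s)\,ds
\]
are of class $C^{0,\alpha}$.
\end{lem}

\begin{proof}
Let $y,y'$ be close to that foot, and let $r=|y-y'|$. Suppose that $t_0\le t<t'$, that $t'\in\II(y')$, and that $z$ cuts $y$ at time $t$. Put $\ell=\min\{|z-y|,1\}$. By \eqref{f:Xi2} and Theorem~\ref{t:reg}, $\lmin(S(y)+tD^2w(y))\le C\ell^\alpha$. Hence
\[
0\le\lmin\big(S(y')+sD^2w(y')\big)\le C(\ell+r)^\alpha\qquad\text{for }s\in[t,t'].
\]
It follows that $t'-t$ and $J(y',s)$ are both at most $C(\ell+r)^\alpha$. By Lemma~\ref{l:cut} we also have $t'-t\le Cr/(\ell+r)$. Therefore
\[
t'-t\le Cr^{\alpha/(1+\alpha)},\qquad\int_t^{t'}J(y',s)\,ds\le Cr^\alpha .
\]
The same holds for negative times. The lemma follows from these bounds, the H\"older continuity of $J$, and the Lipschitz estimate in \eqref{f:fl}.
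\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(i) By Lemma~\ref{l:tau}, the set $\mathcal O$ of the feet of proper rays is open, and $a,b,c,d$ are continuous on it. On the open set $\{y\in\mathcal O,\ a(y)<t<d(y)\}$ the map $\Psi$ is injective and of class $C^{1,\alpha}$, and $J>0$. So $\Psi$ is a diffeomorphism of this set onto $G$, which is therefore open. On it $u\circ\Psi=w+t\LL(V)$, so that $u\in C^1(G)$. Since $u$ grows at the maximal rate along the rays, $Du\circ\Psi=D\rho^0(V,1)$, which is of class $C^{1,\alpha}$.

For an optimal plan, almost every pair $(p,p')$ consists of interior points, and so lies on a proper ray. By \eqref{f:area}, $G$ contains almost all of $X\cup Y$.

(ii) By \eqref{f:eq} and continuity, $\mathfrak m_+=\mathfrak m_-=:\mathfrak m$ for all $y\in\mathcal O$, and $\mathfrak m(y,t)>0$ for $a<t<d$. Write $p=\Psi(y,s)$ and $p'=\Psi(y,s')$. The inner integral in \eqref{f:v} becomes $\int_s^{s'}\zeta(\Psi(y,t))\LL(V(y))\,dt$. For fixed $t$, the condition $s<t<s'$ involves only $p'$ if $t\ge0$, and only $p$ if $t\le0$. By \eqref{f:area}, the distribution of $y$ under the restriction of $\gamma$ to $\{s<t<s'\}$ is therefore $\mathfrak m(y,t)\one_{\{a<t<d\}}\,dy$ on $\mathcal O$. Thus $v=0$ outside $G$, and in $G$
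\begin{equation}\label{f:rep}
v(\Psi(y,t))=\LL(V(y))\,\frac{\mathfrak m(y,t)}{J(y,t)} .
\end{equation}
This gives the asserted regularity. Along a ray $D\rho(Du)=(p'-p)/\rho^0(p'-p)$, so \eqref{f:v} gives \eqref{f:syst}.

(iii) The monotone map sends $\Psi(y,s)$, $a<s<b$, to the point $\Psi(y,t)$, $c<t<d$, determined by
\[
\mathfrak m(y,s)+\mathfrak m(y,t)=\mathfrak m(y,0).
\]
By \eqref{f:area} it pushes $f_X$ to $f_Y$, and it is optimal because it moves points along the rays. On $(a,b)\cup(c,d)$ the derivative $\partial_t\mathfrak m=-f(\Psi)J$ is continuous and nonzero. The assertion follows from Lemma~\ref{l:tau}.

(iv) The second statement follows from Proposition~\ref{p:blow}. The function $J(y,\cdot)$ is a product of $m$ affine functions which are positive on $(a,d)$. So $J(y,s)/J(y,t)$ is at most $((d-s)/(d-t))^m$ for $s<t$, and at most $((s-a)/(t-a))^m$ for $s>t$. By \eqref{f:rep},
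\[
v\le C\min\{t-a,b-a\}\quad\text{if }t\le0,\qquad v\le C\min\{d-t,d-c\}\quad\text{if }t\ge0,
\]
with $C$ independent of the ray.

Let $p_k\in G$ converge to $p\notin G$. Along a subsequence, the rays through $p_k$ converge to a segment containing $p$ and contained in a ray. If this ray is proper, then $p$ is one of its endpoints, so that $t_k-a_k\to0$ or $d_k-t_k\to0$. If it is not proper, then $b_k-a_k\to0$ and $d_k-c_k\to0$ by Proposition~\ref{p:blow}. In both cases $v(p_k)\to0$.
\end{proof}

\begin{rem}\label{r:cut}
Rays can end inside $X$, even for the Euclidean norm and constant densities. Let $Y$ be a ball, and let $X$ be an ellipsoid of revolution whose fixed long axis points to the centre of $Y$. Take $u$ axially symmetric. Suppose that the centre of $X$ lies on a ray contained in the axis. This ray is proper, and on it $J(t)\le CJ(s)$ for $t\in[c,d]$ and $s\in[(a+b)/2,b]$. Then \eqref{f:eq} gives $f_X\le Cf_Y$, with $C$ independent of the width of $X$. This is false if $X$ is thin. For thin $X$ the centre is therefore the common endpoint of several proper rays. At this point $u$ is not differentiable and, by (i), no optimal map is continuous.
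\end{rem}

\begin{thebibliography}{99}
\bibitem{ALL} O.~Alvarez, J.-M.~Lasry and P.-L.~Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. \textbf{76} (1997).
\bibitem{Am} L.~Ambrosio, \emph{Lecture notes on optimal transport problems}, in Lecture Notes in Math. 1812, Springer, 2003.
\bibitem{Ba} K.~Ball, \emph{Logarithmically concave functions and sections of convex sets in $\R^n$}, Studia Math. \textbf{88} (1988).
\bibitem{Be} P.~Bernard, \emph{Lasry--Lions regularization and a lemma of Ilmanen}, Rend. Semin. Mat. Univ. Padova \textbf{124} (2010).
\bibitem{Bo} C.~Borell, \emph{Convex set functions in $d$-space}, Period. Math. Hungar. \textbf{6} (1975).
\bibitem{BB} G.~Bouchitt\'e and G.~Buttazzo, \emph{Characterization of optimal shapes and masses through Monge--Kantorovich equation}, J. Eur. Math. Soc. \textbf{3} (2001).
\bibitem{BL} H.J.~Brascamp and E.H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. \textbf{22} (1976).
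\bibitem{Ca} L.A.~Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. \textbf{5} (1992).
\bibitem{CC} L.A.~Caffarelli and X.~Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.
\bibitem{CFM} L.A.~Caffarelli, M.~Feldman and R.J.~McCann, \emph{Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem{CG} L.A.~Caffarelli and C.E.~Guti\'errez, \emph{Properties of the solutions of the linearized Monge--Amp\`ere equation}, Amer. J. Math. \textbf{119} (1997).
\bibitem{CY} L.A.~Caffarelli and Y.~Yuan, \emph{A priori estimates for solutions of fully nonlinear equations with convex level set}, Indiana Univ. Math. J. \textbf{49} (2000).
\bibitem{CCCG} P.~Cannarsa, P.~Cardaliaguet, G.~Crasta and E.~Giorgieri, \emph{A boundary value problem for a PDE model in mass transfer theory: representation of solutions and applications}, Calc. Var. Partial Differential Equations \textbf{24} (2005).
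\bibitem{Co} T.C.~Collins, \emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations of twisted type}, arXiv:1501.06455.
\bibitem{CI} M.~Colombo and E.~Indrei, \emph{Obstructions to regularity in the classical Monge problem}, arXiv:1311.5868.
\bibitem{CM} G.~Crasta and A.~Malusa, \emph{On a system of partial differential equations of Monge--Kantorovich type}, J. Differential Equations \textbf{235} (2007).
\bibitem{Dw} S.~Dweik, \emph{Lack of regularity of the transport density in the Monge problem}, arXiv:1704.07180.
\bibitem{EG} L.C.~Evans and W.~Gangbo, \emph{Differential equations methods for the Monge--Kantorovich mass transfer problem}, Mem. Amer. Math. Soc. \textbf{137} (1999).
\bibitem{FM} M.~Feldman and R.J.~McCann, \emph{Uniqueness and transport density in Monge's mass transportation problem}, Calc. Var. Partial Differential Equations \textbf{15} (2002), 81--113.
\bibitem{Fi} A.~Figalli, \emph{The Monge--Amp\`ere equation and its applications}, Eur. Math. Soc., 2017.
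\bibitem{FGP} I.~Fragal\`a, M.S.~Gelli and A.~Pratelli, \emph{Continuity of an optimal transport in Monge problem}, J. Math. Pures Appl. \textbf{84} (2005), 1261--1294.
\bibitem{LSW1} Q.-R.~Li, F.~Santambrogio and X.-J.~Wang, \emph{Regularity in Monge's mass transfer problem}, J. Math. Pures Appl. \textbf{102} (2014).
\bibitem{LSW2} Q.-R.~Li, F.~Santambrogio and X.-J.~Wang, \emph{Continuity for the Monge mass transfer problem in two dimensions}, Arch. Ration. Mech. Anal. \textbf{231} (2019).
\bibitem{Mc} R.J.~McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997).
\bibitem{Mo} C.~Mooney, \emph{A proof of the Krylov--Safonov theorem without localization}, arXiv:1811.04914.
\bibitem{Ni} M.~Nisio, \emph{On a non-linear semi-group attached to stochastic optimal control}, Publ. Res. Inst. Math. Sci. \textbf{12} (1976).
\bibitem{Sa} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007).
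\bibitem{TW} N.S.~Trudinger and X.-J.~Wang, \emph{On the Monge mass transfer problem}, Calc. Var. Partial Differential Equations \textbf{13} (2001).
\end{thebibliography}

\end{document}
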